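\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jl}{\langle\lambda\rangle}
\newcommand{\id}{\mathrm{id}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Lifespan of water waves with vorticity]{A short proof of the lifespan
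bound for three-dimensional gravity water waves with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Ginsberg's lower bound for the lifespan of small
three-dimensional gravity water waves with vorticity. If the data have size
$\ve_0$ and the vorticity has size $\ve_1$ in unweighted Sobolev spaces, we
continue the solution until time $\min(c_N/\ve_1,\ve_0^{-N})$, with no
condition on the vorticity at the free boundary. The proof uses coordinates in
which the vorticity feels the waves only at second order, an explicit modified
energy, and the linear Strichartz estimate.
\end{abstract}

\maketitle

\section{Introduction}

We consider an ideal fluid of infinite depth which at time $t$ fills
$\D_t=\{(x,y)\in\R^2\times\R: y<h(t,x)\}$. With gravity normalized to one, its
velocity $v$ and pressure $p$ satisfy:
\begin{alignat}{3}
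 (\pa_t+v\cdot\pa)v&=-\pa p-e_3, &\qquad \div v&=0 &\qquad&\text{in }\D_t,
 \label{euler}\\
 \pa_th+v_1\pa_1h+v_2\pa_2h&=v_3, & p&=0 &&\text{on }\pa\D_t.\label{bc}
\end{alignat}
Here $\pa=(\pa_1,\pa_2,\pa_3)$ with $\pa_3=\pa_y$, and the pressure is
hydrostatic at infinity: $\pa(p+y)\in L^2(\D_t)$. The vorticity is
$\omega=\curl v$. The system conserves
\[
 E_0=\int_{\D_t}|v|^2+\int_{\R^2}h^2,
\]
and it is locally well-posed under the Taylor sign condition:
\begin{equation}\label{tsc}
 -n\cdot\pa p\ge\delta_0>0\quad\text{on }\pa\D_t,
\end{equation}
where $n$ is the outer unit normal. See \cite{SZ,ZZ}, and \cite{CL,Li,CS} for
bounded domains.

When $\omega=0$, small localized data lead to global solutions by the work of
Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu3}. Without localization,
Zheng \cite{Zh} obtained almost global solutions, and Ifrim--Pineau--Tataru
\cite{IPT} recently obtained global ones. For data of size $\ve_0$ with
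vorticity of size $\ve_1$, Ginsberg \cite{Gi} gave the lifespan bound recalled
in Corollary \ref{cor} below. Ginsberg--Pusateri \cite{GP} later reached times
$\ve_1^{-1+}$, uniformly in $\ve_0$, for localized data whose vorticity vanishes
on the boundary. Both papers rest on weighted estimates and pointwise decay. We
use neither, and prove:

\begin{theorem}\label{main}
Fix $N\ge1$ and an integer $N_0\ge8$. There are $c_N>0$, depending only on $N$,
and $\ve^*=\ve^*(N,N_0)>0$ for which the following holds. Let
$h_0\in H^{N_0}(\R^2)$ and $v_0\in H^{N_0}(\D_0)$ satisfy $\div v_0=0$, the
condition \eqref{tsc}, and, for some $\ve_0,\ve_1>0$:
\[
 \|v_0\|_{H^7(\D_0)}+\|h_0\|_{H^7(\R^2)}\le\ve_0\le\ve^*,\qquad
 \|\curl v_0\|_{H^6(\D_0)}\le\ve_1.
\]
Then \eqref{euler}--\eqref{bc} has a unique solution with these data, with
$v(t)\in H^{N_0}(\D_t)$ and $h(t)\in H^{N_0}(\R^2)$, for
\[
 0\le t\le T_*=\min\Big(\frac{c_N}{\ve_1},\frac1{\ve_0^N}\Big).
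\]
\end{theorem}

Let $H^k_w$ denote the Sobolev space for the measure $(1+|x|^2+y^2)^2dxdy$. Its
norm dominates that of $H^k$, and
$\ve_0\ve_1^{-1/3}\le\ve_1^{-1/3}\le\ve_1^{-1}$ when $\ve_0,\ve_1\le1$. So,
with $C_N=\min(c_N,1)$, we recover the main theorem of \cite{Gi} together with
its corollary:

\begin{cor}\label{cor}
Let $N_1\ge6$, $N\ge1$ and $N_0=2NN_1$. Suppose that \eqref{tsc} holds
initially, that $\|v_0\|_{H^{N_0}}+\|h_0\|_{H^{N_0}}\le\ve_0$, and that
$\|\curl v_0\|_{H^{N_1}_w}\le\ve_1$, with $\ve_0,\ve_1$ sufficiently small. Let
$T_\omega$ be the time up to which $\omega\cdot n$ vanishes on $\pa\D_t$. Then
the solution exists, is unique and remains in $H^{N_0}$ until time
\[
 C_N\min\big(\ve_0\ve_1^{-1/3},\,\ve_0^{-N},\,T_\omega\big),
\]
and in fact until time $C_N\min(\ve_1^{-1/3},\ve_0^{-N})$.
\end{cor}

The argument in \cite[Section 2]{Gi} also assumes that a weighted norm of the
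surface data is small. That assumption is absent from the statement there, and
we do not make it. The time scale $1/\ve_1$ is the one suggested heuristically
in \cite{Gi}. Because of the restriction $t\le\ve_0^{-N}$, Theorem \ref{main}
does not contain the result of \cite{GP}.

Our only outside inputs are local well-posedness and the standard inequalities
in the appendices. In particular we use no long-time result or estimate for the
irrotational problem, no expansion of the Dirichlet-to-Neumann map, and no
paradifferential calculus.

\subsection{Outline of the proof}

We parametrize $\D_t$ by a map $\eta=\id+X$ of the lower half-space, where $X$
is the gradient of a harmonic function. To first order, this is how a water wave
displaces the fluid particles. The material derivative therefore becomes
$\pa_t+b\cdot\pa$, where $b$ consists of quadratic terms and a contribution of
the vorticity. The pulled-back vorticity is carried by $b$, so the usual
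transport estimate controls it.

All errors are measured by one function $W(t)$, which is an $L^r$-based norm of
the wave, with $r$ large, plus the square root of the size of the vorticity.
Thus the vorticity counts as a quadratic term. The Strichartz estimate keeps
$\int W^2dt$ small until time $T_*$, and it remains to show that the energy
grows only at the rate $W^2$. In our coordinates the basic energy identity has
just one cubic term of top order, and we cancel it by an explicit correction.
The other cubic terms gain half a derivative, so at frequency $\la$ they have
relative size $W\la^{-1/2}$. If $\la^{1/2}W\ge1$, this is already at most
$W^2$. If $\la^{1/2}W\le1$, we can afford the loss of derivatives in an ordinary
normal form.

The plan of combining a quartic energy estimate with Strichartz estimates is
Zheng's \cite{Zh}. Coordinates on the surface in which the transport velocity
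and the variation of the Taylor coefficient are quadratic are due to Wu
\cite{Wu2,Wu3}. Ours are an explicit variant, extended to the interior. On the
surface they are those of the ``choppy wave'' model \cite{NGC}, and their effect
on the vorticity is familiar from the Lagrangian-mean theory of
Andrews--McIntyre \cite{AM}. We also use Alinhac's good unknown \cite{Al}, in
the manner of \cite{MR}, Shatah's normal forms \cite{Sh}, and the idea of a
modified energy as in \cite{HIT}. The weight in our energy is suggested by the
conservation of wave action \cite{BG}.

\section{Proof of the main theorem}\label{pfsec}

We write $\Omega=\{y<0\}$, identify $\pa\Omega$ with $\R^2$, and set
$\nabla=(\pa_1,\pa_2)$ and $\Lambda=|\nabla|$. The Littlewood--Paley pieces of a
function $f$ on $\R^2$ are $f_\la$, $\la\in2^{\mathbb Z}$, and $\jl=1+\la$.
Implicit constants depend only on $N$ and on the number of derivatives being
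estimated.

We rely on the same local theory as \cite{Gi}, which takes it from
\cite[Theorem B]{SZ}; see also \cite{ZZ}.

\begin{prop}[Local well-posedness]\label{lwp}
Let $h_0\in H^{N_0}(\R^2)$ and $v_0\in H^{N_0}(\D_0)$ satisfy $\div v_0=0$ and
\eqref{tsc}. Then \eqref{euler}--\eqref{bc} has a unique solution which is
bounded in these spaces, on a time interval whose length depends only on
$\delta_0$ and on a bound for the norms of the data.
\end{prop}

For $f:\R^2\to\R$, define the vector field
$\cH f=e^{y\Lambda}(\nabla\Lambda^{-1}f,f)$ on $\Omega$. It is divergence free
and curl free, and its third component equals $f$ on $\pa\Omega$. Our
coordinates are given by the next lemma, proved in Section \ref{eqsec}.

\begin{lemma}\label{coord}
If $\|v\|_{H^7(\D_t)}+\|h\|_{H^7}$ is small enough, there is a unique
$\theta\in L^2(\R^2)$ with
\begin{equation}\label{thetadef}
 \theta(x)=h\big(x+\nabla\Lambda^{-1}\theta(x)\big).
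\end{equation}
With $X=\cH\theta$, the map $\eta=\id+X$ is a diffeomorphism of $\Omega$ onto
$\D_t$, and for $m=0,7,N_0$:
\[
 S_m:=\|v\circ\eta\|_{H^m(\Omega)}+\|\theta\|_{H^m}
 \sim\|v\|_{H^m(\D_t)}+\|h\|_{H^m}.
\]
\end{lemma}

From now on $v$ stands for $v\circ\eta$, and $\div$, $\curl$ are the flat
operators on $\Omega$. The matrix $\pa X$ is symmetric and trace free. The
dispersive variable and the pulled-back vorticity are:
\[
 u=\Lambda^{1/2}\theta+iv_3|_{\pa\Omega},\qquad
 \zeta=\curl\big((I+\pa X)v\big).
\]
We set:
\[
 r=8N,\qquad \ve=\ve_0^{1/3},\qquad \delta=C_0\min(\ve_0,\ve_1),\qquad
 W(t)=\|u(t)\|_{W^{3,r}(\R^2)}+\delta^{1/2}.
\]
By \eqref{piola} below, \eqref{comp} and Sobolev embedding, we can fix
$C_0=C_0(N)$ so that the norms of $\zeta(0)$ in $H^6$ and in $L^2\cap W^{2,r}$
are at most $\delta/4$. Note that $S_7(0)\lesssim\ve^3$, and that
$\delta^{1/2}\le\ve$ if $\ve^*$ is small. Our bootstrap assumptions on $[0,T]$,
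with $\kappa\in(0,1)$ to be chosen, are:
\begin{gather}
 S_7\le\ve,\qquad\int_0^TW^2\,dt\le\kappa,\label{boot1}\\
 \|\zeta\|_{L^2\cap W^{2,r}}\le\delta,\qquad
 \|\zeta\|_{H^6}\le\ve\delta^{1/2}.\label{boot2}
\end{gather}
They imply $\|u\|_{H^{13/2}}+W\lesssim\ve$. In the next three propositions we
assume \eqref{boot1}--\eqref{boot2} with $\ve^*$ small. The constants do not
depend on $\kappa$ or $T$. The first is proved in Section \ref{dispsec}, and the
other two in Section \ref{ensec}.

\begin{prop}\label{disp}
We have $\|u\|_{L^2([0,T];W^{3,r})}\lesssim\ve(1+T)^{1/r}$.
\end{prop}

\begin{prop}\label{vort}
The bounds \eqref{boot2} hold with their right-hand sides multiplied by
$\frac14+C\kappa$.
\end{prop}

\begin{prop}\label{energy}
On $[0,T]$, the condition \eqref{tsc} holds with $\delta_0=\frac12$, and:
\[
 S_7(t)^2\lesssim(\kappa+\ve)\ve^2,\qquad S_{N_0}(t)\le Ce^{Ct}S_{N_0}(0).
\]
\end{prop}

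\begin{proof}[Proof of Theorem \ref{main}]
If $T\le T_*$, then $T\le\ve^{-3N}$ and $\delta T\le C_0c_N$, so Proposition
\ref{disp} gives:
\[
 \int_0^TW^2\,dt\le C\ve^{5/4}+2C_0c_N.
\]
Choose $\kappa$ small, then $c_N$ small, both depending only on $N$, and finally
$\ve^*$ small. Then each bound in \eqref{boot1}--\eqref{boot2} improves by a
factor of $\frac12$. The quantities in these bounds are continuous in time,
since $(v,\theta)$ is locally bounded in $H^8$ and Lipschitz in time with values
in $L^2$. By Propositions \ref{energy} and \ref{lwp}, the solution extends
beyond $T$ by an amount independent of $T\le T_*$. By continuity, it exists and
satisfies \eqref{boot1}--\eqref{boot2} on $[0,T_*]$.
\end{proof}

\section{Derivation of the equations on the half-space}\label{eqsec}

\begin{proof}[Proof of Lemma \ref{coord}]
As a function of $\theta\in L^2$, the right-hand side of \eqref{thetadef} has
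Lipschitz constant at most $\|\nabla h\|_{L^\infty}\ll1$. By \eqref{comp}, for
suitable $C_m$ it preserves the set where $\|\theta\|_{H^m}\le C_m\|h\|_{H^m}$
for $m=0,7,N_0$. This set is closed in $L^2$, so it contains the unique fixed
point. By Plancherel's theorem,
\begin{equation}\label{ext}
 \|\pa\cH f\|_{H^{m-1}(\Omega)}\lesssim\|f\|_{H^{m-1/2}(\R^2)},\qquad m\ge1.
\end{equation}
In particular $\|\pa X\|_{L^\infty}\ll1$, so $\eta$ is bi-Lipschitz. It maps
$\pa\Omega$ onto $\pa\D_t$ by \eqref{thetadef}, and hence $\Omega$ onto $\D_t$.
The equivalence of norms follows from \eqref{comp}.
\end{proof}

The same Lipschitz bound shows that $\theta$ is Lipschitz in time with values in
$L^2$. Differentiating \eqref{thetadef} in time and summing a Neumann series
gives $\pa_t\theta\in H^6$. We define:
\[
 A=(I+\pa X)^{-1},\quad J=\det(I+\pa X),\quad D=A\pa,\quad
 b=A(v-\pa_tX),\quad D_t=\pa_t+b\cdot\pa.
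\]
Then $D_t\eta=v$, so $D$ and $D_t$ are the Eulerian gradient and the material
derivative. In particular $[D_i,D_j]=0$ and $[D_t,D_i]=-(D_iv_j)D_j$, with
summation over repeated indices. On the boundary, $v$ and $\pa_t\eta$ have the
same normal component, so $b$ is tangent to $\pa\Omega$. Let $P=p\circ\eta+y$
and $q=X_3+P$. The system \eqref{euler}--\eqref{bc} becomes:
\begin{equation}\label{flat}
 D_tv+Dq=0,\quad D\cdot v=0\quad\text{in }\Omega,\qquad\qquad
 b_3=P=0\quad\text{on }\pa\Omega.
\end{equation}
We will use the change of variables formulas:
\begin{equation}\label{piola}
 \pa_i(JA_{ij})=0,\qquad JD\cdot f=\div(JAf),\qquad
 \zeta=JA\,(\omega\circ\eta).
\end{equation}

The field $\beta_j=v\cdot\pa_j\eta$ satisfies
$D_t\beta_j+\beta_i\pa_jb_i=\pa_j(\frac12|v|^2-q)$, and $\curl\beta=\zeta$.
Taking the curl gives:
\begin{equation}\label{zetaeq}
 D_t\zeta=\zeta\cdot\pa b-\zeta\div b.
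\end{equation}

Next we write $v=Y+w$, where $Y=\cH(v_3|_{\pa\Omega})$. Then $w_3=0$ on
$\pa\Omega$, and:
\begin{equation}\label{weq}
 \div w=\div\big((I-JA)v\big),\qquad\curl w=\zeta-\curl\big((\pa X)v\big).
\end{equation}
Since $b-w=Y-\pa_tX-(\pa X)b$, we also have:
\begin{equation}\label{beq}
 \div(b-w)=-\div\big((\pa X)b\big),\qquad
 \curl(b-w)=-\curl\big((\pa X)b\big).
\end{equation}
When the right-hand sides of \eqref{weq}--\eqref{beq} are expanded, all second
derivatives of $X$ cancel. This follows from \eqref{piola}, $\Delta X=0$ and
$\curl\pa X_i=0$.

Finally, the pressure satisfies
$D\cdot\big(D(p\circ\eta)+(v\cdot D)v\big)=0$. As $\pa X$ is trace free, we have
$JA^2=I-2\pa X+\Theta(\pa X)$, where $\Theta$ is smooth and vanishes to second
order at $0$. Since $\div((\pa X)e_3)=\Delta X_3=0$, the equation for $P$ has no
linear source:
\begin{equation}\label{Peq}
 \Delta P=\div F,\qquad F=\Theta(\pa X)e_3-JA(v\cdot D)v+(I-JA^2)\pa P.
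\end{equation}

\section{Elliptic estimates and the equation on the boundary}\label{ellsec}

Fix a time and $m\in\{7,N_0\}$. In this section $W\ll1$ and $M$ may be any
positive numbers with:
\begin{equation}\label{H}
 \|u\|_{W^{3,r}}\le W,\qquad\|\zeta\|_{L^2\cap W^{2,r}}\le W^2,\qquad
 S_m\le M,\qquad\|\zeta\|_{H^{m-1}}\le WM.
\end{equation}
The bootstrap assumptions give \eqref{H} with $m=7$, $W=W(t)$ and $M=\ve$. For a
function on $\Omega$, we write:
\[
 f=O_k\quad\text{if}\quad\|f\|_{W^{2,r}}\lesssim W^k\ \text{ and }\
 \|f\|_{H^{m-1}}\lesssim W^{k-1}M.
\]
This implies $\|f\|_{W^{1,\infty}}\lesssim W^k$. By \eqref{moser},
$O_kO_l=O_{k+l}$. Similarly $fO_l=O_{k+l}$ if $|f|\lesssim W^k$ and
$\pa f=O_k$, and a smooth function of an $O_1$ quantity which vanishes to order
$k$ at $0$ is $O_k$.

By a \emph{wave of degree $d$} we mean a function
$e^{y\Lambda}\fm(\nabla)u$ or $e^{y\Lambda}\fm(\nabla)\bar u$, where $\fm$ is a
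fixed symbol, smooth away from $0$ and homogeneous of degree $d$. The entries of
$\pa^jX$ are sums of waves of degree $j-\frac12$, and those of $\pa^jY$ are sums
of waves of degree $j$.

\begin{lemma}\label{sizes}
If \eqref{H} holds, then:
\begin{gather}
 \pa X,\ \pa Y,\ \pa v,\ \pa q=O_1,\qquad
 \pa w,\ \pa b,\ \pa P,\ \pa_tv+\pa X_3=O_2,\label{sizes1}\\
 |Y|+|v|\lesssim W,\qquad
 |w|+|b|+|\pa_t\pa X-\pa Y|+|\pa_t\pa P|\lesssim W^2.\label{sizes2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{poisson}, the piece of frequency $\la$ of a wave of degree $d$ has
$L^r(\Omega)$ norm $\lesssim\la^{d-1/r}\jl^{-3}W$. This is summable for
$\frac12\le d\le3$. Together with \eqref{ext} and the trace theorem, it gives
$\pa X,\pa Y=O_1$. Bernstein's inequality gives
$|Y|\lesssim\sum_\la\la^{2/r}\jl^{-3}W\lesssim W$.

By \eqref{weq}, $(\div w,\curl w)=(0,\zeta)+O_1\pa v=O_2+O_1\pa w$. We apply
\eqref{dc1} and absorb the last term, first in $W^{2,r}$ and then in $H^{m-1}$.
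This gives $\pa w=O_2$. Next, \eqref{dc2} and \eqref{weq} give
$\|w\|_{L^\infty}\lesssim W^2+W\|w\|_{L^\infty}$, so $|w|\lesssim W^2$. The
same two steps applied to \eqref{beq} give $\pa b=O_2$ and $|b|\lesssim W^2$.
In \eqref{Peq} we now have $F=O_2+O_1\pa P$, so \eqref{dir} gives $\pa P=O_2$.
The absorbed norms are finite: each of these linear problems is a small
perturbation of a flat one, so its unique solution with gradient in $L^2$ is
given by a Neumann series which converges in those norms.

It follows that $\pa_tv=-b\cdot\pa v-A\pa q=-\pa X_3+O_2$. From
$\pa_tX=v-b-(\pa X)b$ we get $\|\pa_t\pa X-\pa Y\|_{W^{1,r}}\lesssim W^2$.
Hence $\|\pa_tF\|_{W^{1,r}}\lesssim W^2+W\|\pa_t\pa P\|_{W^{1,r}}$. Applying
\eqref{dir} to difference quotients of \eqref{Peq} in time gives
$\|\pa_t\pa P\|_{W^{1,r}}\lesssim W^2$, and $W^{1,r}\subset L^\infty$.
\end{proof}

We now derive the equation for $u$. Let $L=\pa_t+i\Lambda^{1/2}$. The
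\emph{size} of a symbol, which is the constant in H\"older's inequality on
dyadic pieces, is defined in Appendix \ref{harmsec}.

\begin{lemma}\label{ueq}
If \eqref{H} holds, then $Lu=Q+\cR$ with
$\|\cR\|_{H^{m-3/2}}\lesssim W^2M$. Here $Q$ is a sum of fixed bilinear Fourier
multipliers acting on $u$ and $\bar u$. Their symbols have size
$(\la_1\la_2)^{1/2}$, where $\la_1,\la_2$ are the frequencies of the inputs.
\end{lemma}

\begin{proof}
Let $\Theta_2$ be the quadratic part of $\Theta$, let
$F_2=\Theta_2(\pa X)e_3-(Y\cdot\pa)Y$, and solve $\Delta P_2=\div F_2$ with
$P_2=0$ on $\pa\Omega$. Lemma \ref{sizes} gives $F-F_2=O_3$, so
$\pa(P-P_2)=O_3$ by \eqref{dir}. Since $A=I-\pa X+O_2$, \eqref{flat} gives:
\[
 \pa_tv_3=-\pa_3X_3+|\pa_3X|^2-\pa_3P_2+O_3.
\]
On $\pa\Omega$ we have $\pa_3X_3=\Lambda\theta$ and
$\pa_t\theta=v_3-b\cdot\nabla\theta$. Evaluating $\pa_3P_2|_{\pa\Omega}$ by
Green's formula, we obtain $Lu=Q+\cR$ with:
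\[
 Q=i|\pa_3X|^2\big|_{\pa\Omega}-i\int_{-\infty}^0e^{y\Lambda}\div F_2\,dy,
 \qquad\cR=-\Lambda^{1/2}(b\cdot\nabla\theta)+O_3\big|_{\pa\Omega}.
\]
The bound for $\cR$ follows from the trace theorem and, on $\R^2$:
\[
 \|b\cdot\nabla\theta\|_{H^{m-1}}\lesssim\|b\|_{L^\infty}\|\theta\|_{H^m}
 +\|\nabla b\|_{H^{m-2}}\|\nabla\theta\|_{L^\infty}\lesssim W^2M.
\]
The first term of $Q$ consists of products of two waves of degree $\frac12$.
Since $\div Y=0$, $\div F_2$ consists of products of waves of degrees
$(\frac12,\frac32)$ or $(1,1)$, and the integral in $y$ contributes the factor
$(|\xi_1|+|\xi_2|+|\xi_1+\xi_2|)^{-1}$. Lemma \ref{symb} gives the stated size.
\end{proof}

Let $\|f\|_*=\sum_\la\jl^{3/2}\|f_\la\|_{L^\infty}$. By Bernstein's inequality,
$\|u\|_*\lesssim W$. Placing the input of lower frequency in $L^\infty$, we
find:
\[
 \|Q_\la\|_{L^\rho}\lesssim W\sum_{\la'\gtrsim\la}(\la')^{1/2}
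 \|u_{\la'}\|_{L^\rho},\qquad\rho=2,r.
\]
In particular $\|Q_\la\|_{L^\infty}\lesssim\la^{2/r}\jl^{-5/2}W^2$. Under the
bootstrap assumptions we therefore have:
\begin{equation}\label{nonlin}
 \|Lu\|_*\lesssim W^2,\qquad
 \|\Lambda^6Q\|_{L^2}+\sup_\la\,\jl^5\|Lu_\la\|_{L^2}\lesssim\ve W,\qquad
 \|\cR\|_{H^{11/2}}\lesssim\ve W^2.
\end{equation}

\section{Energy estimates}\label{ensec}

We continue to assume \eqref{H}. Since $b$ is tangent to $\pa\Omega$ and
$|\pa b|\lesssim W^2$, both on $\Omega$ and on $\pa\Omega$ we have:
\begin{equation}\label{reyn}
 \frac d{dt}\int f=\int D_tf+O(W^2\|f\|_{L^1}).
\end{equation}

\subsection{Proof of Proposition \ref{vort}}

Differentiating \eqref{zetaeq} and using \eqref{reyn} and \eqref{moser} gives
the transport estimate:
\begin{equation}\label{transport}
 \Big|\frac d{dt}\|\zeta\|_{W^{k,\rho}}\Big|\lesssim
 W^2\|\zeta\|_{W^{k,\rho}}+\|\pa b\|_{W^{k,\rho}}\|\zeta\|_{L^\infty},
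\end{equation}
where the last term is absent if $k=0$. For the norms of $L^2$ and $W^{2,r}$,
the right-hand side is $\lesssim W^2\delta$. For $H^6$ it is
$\lesssim W^2\ve\delta^{1/2}+W\ve\delta\lesssim W^2\ve\delta^{1/2}$, because
$\delta^{1/2}\le W$. We integrate in time, recalling that the initial norms are
at most $\delta/4\le\ve\delta^{1/2}/4$. \qed

\subsection{The differentiated equations}

Let $Z=\nabla^\alpha$ be a horizontal derivative of order $m$. We define:
\[
 U=ZX,\qquad V=Zv-U\cdot Dv,\qquad\Pi=Zq-U\cdot Dq,\qquad
 \nu=Ae_3,\qquad a=1-\pa_3P.
\]
In this subsection $O(\cdot)$ refers to the $L^2$ norm. By Lemma \ref{sizes},
$U,V,\Pi$ are $O(M)$ in $\Omega$, $U$ is $O(M)$ on $\pa\Omega$, and:
\begin{equation}\label{linpart}
 V=ZY+O(WM),\qquad\Pi=ZX_3+O(WM)\qquad\text{in }\Omega.
\end{equation}
We write $C(f)$ for any fixed linear combination of products of entries of
$\pa^jX$ and $\pa^{m+2-j}f$, with $2\le j\le m$.

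\begin{lemma}\label{system}
In $\Omega$ we have:
\begin{align}
 D_tV+D\Pi&=-V\cdot Dv+C(X)+O(W^2M),\label{sys1}\\
 D\cdot V&=C(Y)+O(W^2M),\label{sys2}\\
 D_tU&=V+O(WM),\label{sys3}
\end{align}
and on $\pa\Omega$ we have:
\begin{equation}\label{sys4}
 \Pi=a\,\nu\cdot U,\qquad D_t\Pi=a\,\nu\cdot V+O(W^2M).
\end{equation}
\end{lemma}

\begin{proof}
Applying $Z$ to $v=\pa_tX+b+b\cdot\pa X$ gives:
\begin{equation}\label{Zv}
 Zv=D_tU+(I+\pa X)Zb+O(W^2M),
\end{equation}
both in $\Omega$ and on $\pa\Omega$. Indeed, in the omitted terms $m-2$
horizontal derivatives are shared between $\nabla b$ and $\nabla\pa X$, so
\eqref{moser} and the trace theorem apply. Since $Zb=O(WM)$ in $\Omega$, this
proves \eqref{sys3}.

Let $f$ be $q$ or a component of $v$. The top-order part of $ZA$ is
$-A(\pa U)A$, so:
\begin{equation}\label{alinhac}
 ZD_if=D_iZf-(D_iU_j)D_jf+R_i(f)=D_i(Zf-U\cdot Df)+U\cdot DD_if+R_i(f).
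\end{equation}
Here $R_i(f)$ is a sum of products $\pa^{j_0}f\,\pa^{j_1}X\cdots\pa^{j_k}X$,
with coefficients smooth in $\pa X$, where $1\le j_l\le m$ and
$\sum_l(j_l-1)=m$. At least two of the $j_l$ are $\ge2$. Applying \eqref{moser}
to the second derivatives of the corresponding factors shows that the product is
$O(W^kM)$. Up to $O(W^2M)$, we may therefore keep only the terms with $k=1$,
evaluate their coefficients at $\pa X=0$, and, by \eqref{sizes1}, replace $q$ by
$X_3$ and $v$ by $Y$. Now $D\cdot v=0$ gives \eqref{sys2}. Moreover
$[Z,b\cdot\pa]v=O(W^2M)$ by \eqref{moser}, so \eqref{sys3} and \eqref{flat}
give:
\[
 ZD_tv=D_t(V+U\cdot Dv)+O(W^2M)=D_tV+V\cdot Dv-U\cdot DDq+O(W^2M).
\]
Adding \eqref{alinhac} with $f=q$ proves \eqref{sys1}.

On $\pa\Omega$ we have $Zq=U_3$. Since $q=\eta_3-y+P$ and $\nu=Dy$, we also have
$Dq=e_3-a\nu$ there. Hence $\Pi=a\,\nu\cdot U$. To differentiate this, note that
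$|D_ta|\lesssim W^2$ and that $D_t\nu_i=D_ib_3-\nu_jD_iv_j$, where
$|Db_3|\lesssim W^2$. Finally $\nu\cdot(I+\pa X)Zb=Zb_3=0$ on $\pa\Omega$, so
\eqref{Zv} gives $\nu\cdot D_tU=\nu\cdot Zv+O(W^2M)$. This proves \eqref{sys4}.
\end{proof}

\subsection{The modified energy}

A \emph{good term} is an integral $\int_\Omega y^sf_1f_2f_3$, where
$s\in\{0,1\}$ and the $f_j$ are waves whose degrees satisfy:
\[
 d_1,d_2,d_3\ge\tfrac32,\qquad d_1+d_2+d_3=2m+1+s.
\]
We write $\equiv$ for equality up to a fixed finite sum of good terms and an
error $O(W^2M^2)$.

Below, $i,j$ run over $1,2,3$ and $k,l$ over $1,2$. Fix a horizontal derivative
$Z'$ of order $m-1$, and let $U_k,V_k,\Pi_k$ be the unknowns corresponding to
$Z_k=\pa_kZ'$. For a vector field $f$, set:
\[
 \sigma_{kl}(f)=\tfrac14(\pa_kf_l+\pa_lf_k)+\tfrac12\delta_{kl}\pa_3f_3.
\]
With $G_{kl}=\delta_{kl}+\sigma_{kl}(X)$, we define:
\begin{gather*}
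 E_1=\int_\Omega G_{kl}V_k\cdot V_l+\int_{\pa\Omega}a^{-1}G_{kl}\Pi_k\Pi_l,
 \qquad E_2=\int_\Omega\sigma_{kl}(v)\,V_k\cdot(I+\pa X)U_l,\\
 \E_m=E_0+\|\zeta\|_{H^{m-1}}^2+\sum_{Z'}(E_1+E_2).
\end{gather*}

\begin{prop}\label{ident}
If \eqref{H} holds, then $\E_m\sim S_m^2$ and $\frac d{dt}\E_m\equiv0$.
\end{prop}

\begin{proof}
By \eqref{sys4},
$E_1+E_2=\sum_k(\|Z_kv\|_{L^2}^2+\|Z_k\theta\|_{L^2}^2)+O(WS_m^2)$. The
derivative $\pa_3v$ is a linear combination of $\nabla v$, $\div v$ and
$\curl v$. By \eqref{weq}, the last two have $H^{m-1}$ norm
$\lesssim\|\zeta\|_{H^{m-1}}+WS_m$, and $\|\zeta\|_{H^{m-1}}\lesssim S_m$. Since
$E_0\sim S_0^2$, it follows that $\E_m\sim S_m^2$.

The term $E_0$ is constant, and $\frac d{dt}\|\zeta\|^2_{H^{m-1}}\equiv0$ by
\eqref{transport}. We will show that $\frac d{dt}E_1\equiv\cP-\cK$ and
$\frac d{dt}E_2\equiv\cK-\cP$, where:
\[
 \cK=\int_\Omega\sigma_{kl}(Y)\,Z_kY\cdot Z_lY,\qquad
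 \cP=\int_{\pa\Omega}\sigma_{kl}(Y)\,\Pi_k\Pi_l.
\]
We may integrate by parts as if $U,V,\Pi$ were smooth. Indeed, their spatial
derivatives lie in $L^2_yH^{-1}_x$, the trace of $V$ lies in $H^{-1}$, and
$A,b,a$ are Lipschitz. By Friedrichs' lemma, their mollifications in $x$ satisfy
the equations of Lemma \ref{system} up to errors which tend to zero in $L^2$.

In a cubic expression we may replace each factor by its linear part, at the cost
of $O(W^2M^2)$. This follows from \eqref{linpart} and Lemma \ref{sizes}, which
gives in particular the pointwise relations $D_t\pa X=\pa Y+O(W^2)$ and
$D_t\pa v=-\pa^2X_3+O(W^2)$. Also $\pa_jA_{ij}=-\Delta X_i+O(W^2)=O(W^2)$, so
\[
 \int_\Omega D\cdot f=\int_{\pa\Omega}\nu\cdot f+O(W^2\|f\|_{L^1}).
\]

\emph{Step 1: the derivative of $E_1$.} We use \eqref{reyn}, \eqref{sys1} and
\eqref{sys4}, and integrate the term $D\Pi_k$ by parts. The two boundary
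integrals $\pm2\int G_{kl}\Pi_k\,\nu\cdot V_l$ cancel, and the terms containing
$D_tG_{kl}$ give $\cK+\cP$. Thus:
\[
 \frac{dE_1}{dt}\equiv\cK+\cP-2\int_\Omega\pa_iY_j\,Z_kY_i\,Z_kY_j
 +2\int_\Omega\Big(V_k\cdot C(X)+\Pi_k\,D\cdot V_k+\Pi_kV_l\cdot DG_{kl}\Big).
\]
By \eqref{sys2}, the linear parts of the factors in the last integral have
degrees
\[
 (m,\,j-\tfrac12,\,m+\tfrac32-j),\qquad(m-\tfrac12,\,j-\tfrac12,\,m+2-j),
 \qquad(m-\tfrac12,\,m,\,\tfrac32),
\]
where in this display $2\le j\le m$. These are good terms. The first integral is
not, because $\pa Y$ has degree one.

\emph{Step 2: the remaining cubic term.} Write $Z'Y=\pa\psi$ with $\psi$
harmonic, and denote derivatives of $\psi$ by subscripts. Let
$\Gamma_{kl}=\psi_{ik}\psi_{il}=Z_kY\cdot Z_lY$. For fixed $k,l$, the tensor
\[
 \tau_{ij}=\psi_{ik}\psi_{jl}+\psi_{jk}\psi_{il}-\delta_{ij}\Gamma_{kl}
\]
is divergence free. If $g$ is an entry of $\pa Y$, integrating
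$\pa_j(yg\tau_{ij})$ over $\Omega$ gives:
\[
 \int_\Omega g\,\tau_{i3}=-\int_\Omega y\,\pa_jg\,\tau_{ij}\equiv0,
\]
since the degrees on the right are $(2,m,m)$. Taking $i=3$, we see that in an
integral against $g$ we may replace $\psi_{3k}\psi_{3l}$ by
$\frac12\Gamma_{kl}$. The same is then true of
$\psi_{1k}\psi_{1l}+\psi_{2k}\psi_{2l}=\Gamma_{kl}-\psi_{3k}\psi_{3l}$. Taking
$i\le2$ and $l=k$, we may replace $\psi_{ik}\psi_{3k}$ by zero. Therefore:
\[
 \int_\Omega\pa_iY_j\,\psi_{ik}\psi_{jk}\equiv
 \frac12\int_\Omega\big(\pa_kY_l\,\Gamma_{kl}+\pa_3Y_3\,\Gamma_{kk}\big)=\cK,
\]
and so $\frac d{dt}E_1\equiv\cP-\cK$.

\emph{Step 3: the derivative of $E_2$.} We have $D_tV_k=-D\Pi_k+O(WM)$ in
$L^2$, and $D\Pi_k\cdot(I+\pa X)U_l=\div(\Pi_kU_l)$ because $\div U_l=0$. On
$\pa\Omega$, \eqref{sys4} gives $e_3\cdot U_l=\Pi_l+O(WM)$ in $L^2$. Using
\eqref{sys3} and integrating by parts, we get:
\[
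 \frac{dE_2}{dt}\equiv\cK-\cP+\int_\Omega\Big(\big(D_t\sigma_{kl}(v)\big)
 V_k\cdot U_l+\Pi_kU_l\cdot\pa\sigma_{kl}(v)\Big).
\]
The last integral has degrees $(\frac32,m,m-\frac12)$ and
$(m-\frac12,m-\frac12,2)$, so it is $\equiv0$.
\end{proof}

\subsection{Estimates for the good terms}

\begin{lemma}\label{good}
Let $\cC$ be a good term. If \eqref{H} holds, then $|\cC|\lesssim WM^2$. If
$m=7$ and \eqref{boot1}--\eqref{boot2} hold, then for $t\le T$:
\[
 \Big|\int_0^t\cC\,dt'\Big|\lesssim(\kappa+\ve)\ve^2.
\]
\end{lemma}

\begin{proof}
After integration in $y$, $\cC$ is a trilinear form in $u,\bar u$. Its symbol is
a constant times $\fm_1(\xi_1)\fm_2(\xi_2)\fm_3(\xi_3)(\sum|\xi_j|)^{-1-s}$. By
Lemma \ref{symb} it has size $\mu^{3/2}\la^{2m-3/2}$, where $\mu$ is the lowest
and $\la$ the highest of the three frequencies. Write $\cC=\sum_\la\cC_\la$
according to the highest frequency. Throughout, we place the factor of lowest
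frequency in $L^\infty$ and the other two in $L^2$. With
$\alpha_\la=\la^{m-1/2}\sum_{\la'\sim\la}\|u_{\la'}\|_{L^2}$, this gives:
\[
 |\cC_\la|\lesssim W\la^{-1/2}\alpha_\la^2,\qquad
 \sum_\la(1+\la^{-1/2})\alpha_\la^2\lesssim\|u\|_{H^{m-1/2}}^2\lesssim M^2,
\]
which proves the first claim.

Now let $m=7$ and $M=\ve$. Along the linear flow $Lu=0$, a time derivative
multiplies the symbol by $i\Phi$, with $\Phi$ as in Lemma \ref{symb}. Let
$\cI_\la$ be the form obtained from $\cC_\la$ by dividing its symbol by $i\Phi$.
The new symbol has size $\mu\la^{25/2}$, and
$\cC_\la=\frac d{dt}\cI_\la-\cJ_\la$, where $\cJ_\la$ is the sum of the three
terms in which one argument of $\cI_\la$ is replaced by $Lu$ or its conjugate.
Set $\gamma(t)=\sum_\mu\mu\|u_\mu\|_{L^\infty}$. This function is Lipschitz, and
$\gamma+|\gamma'|\lesssim\|u\|_*+\|Lu\|_*\lesssim W$. By \eqref{nonlin}:
\[
 |\cI_\la|\lesssim\gamma\la^{-1/2}\alpha_\la^2,\qquad
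 |\cJ_\la|\lesssim W^2\la^{-1/2}\alpha_\la^2
 +\gamma\,\alpha_\la\beta_\la\big(W+\la^{1/2}W^2\big),
\]
where
\[
 \beta_\la=\sum_{\la'\sim\la}\Big(W^{-1}\la^6\|Q_{\la'}\|_{L^2}
 +W^{-2}\la^{11/2}\|\cR_{\la'}\|_{L^2}\Big),\qquad
 \sum_\la\beta_\la^2\lesssim\ve^2.
\]
The factor $\la^{1/2}$ is the loss of derivatives. To remove it, we set
$\chi_\la=(1+\la^{1/2}\gamma)^{-1}$ and write:
\[
 \cC_\la=\frac d{dt}(\chi_\la\cI_\la)+(1-\chi_\la)\cC_\la-\chi_\la'\cI_\la
 -\chi_\la\cJ_\la.
\]
We have $1-\chi_\la+|\chi_\la'|\lesssim\la^{1/2}W$ and
$\chi_\la\la^{1/2}\gamma\le1$. So the last three terms are bounded by a multiple
of $W^2\big((1+\la^{-1/2})\alpha_\la^2+\alpha_\la\beta_\la\big)$, whose sum over
$\la$ is $\lesssim W^2\ve^2$. Since
$\sum_\la|\cI_\la|\lesssim W\ve^2\lesssim\ve^3$, integrating in time proves the
second claim.
\end{proof}

\subsection{Proof of Proposition \ref{energy}}

On $\pa\Omega$ we have $D(p\circ\eta)=-a\nu$, so
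$-n\cdot\pa p=a|\nu|=1+O(\ve)\ge\frac12$. Proposition \ref{ident} and Lemma
\ref{good}, with $m=7$ and $M=\ve$, give
$S_7(t)^2\lesssim S_7(0)^2+(\kappa+\ve)\ve^2\lesssim(\kappa+\ve)\ve^2$.

For $m=N_0$, we take $W$ in \eqref{H} to be a small constant depending on $N$
and $N_0$, and $M$ to be a large multiple of $S_m$. This is allowed if $\ve^*$
is small, because $\|\zeta\|_{H^{m-1}}\lesssim S_m$. Proposition \ref{ident} and
the first part of Lemma \ref{good} give $\frac d{dt}\E_m\lesssim\E_m$, and we
conclude by Gr\"onwall's inequality. \qed

\section{Dispersive estimates}\label{dispsec}

\begin{proof}[Proof of Proposition \ref{disp}]
Let $\B$ be obtained from $Q$ by dividing each symbol by $i\Phi$, with the signs
in $\Phi$ determined by the inputs $u,\bar u$. Omitting complex conjugates from
the notation, $\tilde u=u-\B(u,u)$ satisfies:
\[
 L\tilde u=\cR-\B(Lu,u)-\B(u,Lu).
\]
If $\la_3$ is the output frequency, the symbols of $\B$ have size
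$(\la_1\la_2/\min_j\la_j)^{1/2}\sim\la_3^{-1/2}\max(\la_1,\la_2)$. Hence:
\[
 \|\B(f,g)_\la\|_{L^2}\lesssim\la^{-1/2}\sum_{\la'\gtrsim\la}\la'
 \big(\|f\|_*\|g_{\la'}\|_{L^2}+\|g\|_*\|f_{\la'}\|_{L^2}\big).
\]
With $c_\la=\la^{-1/2}\jl^{-4}$, the bounds \eqref{nonlin} now give:
\[
 \|\B(u,u)_\la\|_{L^2}\lesssim c_\la\ve W,\qquad
 \|\tilde u_\la(0)\|_{L^2}\lesssim c_\la\ve,\qquad
 \|L\tilde u_\la\|_{L^2}\lesssim c_\la\ve W^2.
\]
We apply \eqref{str} and H\"older's inequality in time to $\tilde u_\la$, and
Bernstein's inequality to $\B(u,u)_\la$. Since $\int_0^TW^2dt\le1$, we obtain:
\[
 \|u_\la\|_{L^2([0,T];L^r)}\lesssim c_\la\ve
 \big(T^{1/r}\la^{\frac34-\frac3{2r}}+\la^{1-\frac2r}\big).
\]
As $r\ge8$, both exponents of $\la$ lie strictly between $\frac12$ and $1$. We
can therefore multiply by $\jl^3$ and sum over $\la$.
\end{proof}

\appendix

\section{Product and composition inequalities}

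We use two standard consequences of the Gagliardo--Nirenberg inequalities; see
\cite[Chapter 13]{Ta}. On $\R^2$ or $\Omega$, if $1<\rho<\infty$ and
$\sum_j|\alpha_j|=k$, then:
\begin{equation}\label{moser}
 \Big\|\prod_j\pa^{\alpha_j}f_j\Big\|_{L^\rho}\lesssim
 \sum_j\|\pa^kf_j\|_{L^\rho}\prod_{i\ne j}\|f_i\|_{L^\infty}.
\end{equation}
If $g=f\circ(\id+F)$ on one of these domains, $\|\pa F\|_{L^\infty}\ll1$ and
$k\ge1$, then by the chain rule:
\begin{equation}\label{comp}
 \|g\|_{H^k}\lesssim\|f\|_{H^k}+\|\pa f\|_{L^\infty}\|\pa F\|_{H^{k-1}}.
\end{equation}
The same holds with $f$ and $g$ exchanged, and $\|g\|_{L^2}\sim\|f\|_{L^2}$.

\section{Estimates from harmonic analysis}\label{harmsec}

If $\fm$ is smooth away from $0$ and homogeneous of degree $d$, then rescaling
the kernel shows that for $y\le0$, $1\le\rho\le\infty$ and some $c>0$:
\begin{equation}\label{poisson}
 \|e^{y\Lambda}\fm(\nabla)f_\la\|_{L^\rho(\R^2)}\lesssim
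 e^{c\la y}\la^d\|f_\la\|_{L^\rho(\R^2)}.
\end{equation}
The Hessian of $|\xi|^{1/2}$ is nondegenerate, so at frequency one the kernel of
$e^{-it\Lambda^{1/2}}$ is $O(|t|^{-1})$. By \cite{KT} and scaling, for
$2<r<\infty$ and $\frac1s+\frac1r=\frac12$ we have the Strichartz estimate:
\begin{equation}\label{str}
 \|f_\la\|_{L^s([0,T];L^r)}\lesssim\la^{\frac34-\frac3{2r}}
 \big(\|f_\la(0)\|_{L^2}+\|Lf_\la\|_{L^1([0,T];L^2)}\big).
\end{equation}

We regard the symbol $\fm$ of a bilinear operator or trilinear form as a
function on $\{\xi_1+\xi_2+\xi_3=0\}\cong\R^4$. We say that it has \emph{size}
$S=S(\la_1,\la_2,\la_3)$ if, for each $\varphi\in C_c^\infty(\R^2\setminus0)$,
the Fourier transform of $\fm\prod_j\varphi(\xi_j/\la_j)$ has $L^1$ norm
$\lesssim_\varphi S$, uniformly in the dyadic numbers $\la_j$. On such dyadic
pieces the operator is a superposition of products of translates, so it obeys
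H\"older's inequality with constant $\lesssim S$. Sizes multiply when symbols
are multiplied. Note that the two largest $\la_j$ are always comparable.

\begin{lemma}\label{symb}
A function of $\xi_j$ which is smooth away from $0$ and homogeneous of degree
$d$ has size $\la_j^d$. The symbol $(\sum_j|\xi_j|)^{-1}$ has size
$(\max_j\la_j)^{-1}$. For any choice of signs in
\[
 \Phi=\pm|\xi_1|^{1/2}\pm|\xi_2|^{1/2}\pm|\xi_3|^{1/2},
\]
the symbol $1/\Phi$ has size $(\min_j\la_j)^{-1/2}$.
\end{lemma}

\begin{proof}
Relabel so that $\mu=\la_1$ is the smallest frequency and $\la=\la_2\sim\la_3$,
and use $\xi_1,\xi_2$ as coordinates. By rescaling, $\fm$ has size $S$ provided
that on the support of the cutoffs:
\begin{equation}\label{symbd}
 |\pa_{\xi_1}^\alpha\pa_{\xi_2}^\beta\fm|\lesssim
 S\mu^{-|\alpha|}\la^{-|\beta|}\quad\text{for all }\alpha,\beta.
\end{equation}
This gives the first two claims. If $0<s_1\le s_2\le s_3\le s_1+s_2$, then
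$\sqrt{s_3}\le\sqrt{s_2}+\frac12\sqrt{s_1}$, and therefore
$|\Phi|\gtrsim\mu^{1/2}$. It remains to check that $\Phi$ satisfies
\eqref{symbd} with $S=|\Phi|$. This is clear if $\mu\sim\la$ or if the last two
signs agree, since then $|\Phi|\sim\la^{1/2}$. Otherwise $\mu\ll\la$, and
\[
 |\xi_3|^{1/2}-|\xi_2|^{1/2}
 =\int_0^1\frac{\xi_1\cdot(\xi_2+s\xi_1)}{2|\xi_2+s\xi_1|^{3/2}}\,ds
\]
satisfies \eqref{symbd} with $S=\mu\la^{-1/2}\le\mu^{1/2}$, while
$|\xi_1|^{1/2}$ satisfies it with $S=\mu^{1/2}$.
\end{proof}

\section{Elliptic systems on the half-space}

\begin{lemma}
Let $1<\rho<\infty$, $3<r<\infty$ and $k\ge0$. If $\pa P\in L^2(\Omega)$,
$\Delta P=\div F$ and $P=0$ on $\pa\Omega$, then:
\begin{equation}\label{dir}
 \|\pa P\|_{W^{k,\rho}}\lesssim\|F\|_{W^{k,\rho}}.
\end{equation}
If $f\in L^6(\Omega)$ is a vector field with $\pa f\in L^2$ and $f_3=0$ on
$\pa\Omega$, then:
\begin{equation}\label{dc1}
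 \|\pa f\|_{W^{k,\rho}}\lesssim\|(\div f,\curl f)\|_{W^{k,\rho}}.
\end{equation}
If moreover $(\div f,\curl f)=g+\pa_jF_j$, then:
\begin{equation}\label{dc2}
 \|f\|_{L^\infty}\lesssim\|g\|_{L^2\cap L^r}+\|F\|_{W^{1,r}}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $P$ and $f_3$ oddly, and $f_1,f_2$ evenly, across $y=0$. For $k=0$,
\eqref{dir} and \eqref{dc1} are then the Calder\'on--Zygmund inequality on
$\R^3$. For $k>0$, we differentiate horizontally and recover the vertical
derivatives from the equations.

By the Biot--Savart law, the extension of $f$ is the convolution of its
divergence and curl with a kernel which is homogeneous of degree $-2$. Cut this
kernel smoothly into a piece supported in the unit ball and a piece $K$
vanishing near $0$. The first piece lies in $L^{r'}$, since $r'<\frac32$, so it
contributes at most $C\|g+\pa_jF_j\|_{L^r}$. Since $K\in L^2$, its action on $g$
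is bounded by $C\|g\|_{L^2}$. For its action on $\pa_jF_j$, we integrate by
parts in each half-space. We have $\pa K\in L^{r'}(\R^3)$, and the restrictions
of $K$ to horizontal planes are uniformly bounded in $L^{r'}(\R^2)$. So the
result is $\lesssim\|F\|_{L^r(\Omega)}+\|F\|_{L^r(\pa\Omega)}
\lesssim\|F\|_{W^{1,r}}$.
\end{proof}

\end{document}
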